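\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\rd}{\partial}
\newcommand{\omg}{\omega}
\newcommand{\Gmm}{\Gamma}
\newcommand{\gmm}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}

\begin{document}

\title{On vortex stretching for swirling axisymmetric flows\\ without reflection symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider axisymmetric Euler flows with swirl whose meridional circulation vanishes on each level curve of $ru^\theta$. Every pure swirl datum has this property. We find a monotone Lagrangian quantity for such flows, and show that it forces infinite vortex stretching whenever the superlevel sets of the swirl have no holes. No reflection symmetry and no sign of the azimuthal vorticity are needed. In $\bbR^3$, we prove that the $C^{1/2}$ norm of the vorticity is unbounded for all such smooth data, and that the vorticity maximum is unbounded for an explicit class of classical solutions. In a periodic pipe, the vorticity maximum is unbounded for an open set of smooth axisymmetric data with no swirl on the wall. For the datum in Hou's computation of an interior singularity, we obtain blow-up or growth at the rate $(t/\log t)^{1/3}$.
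\end{abstract}

\tableofcontents

\section{Introduction}

The motion of an ideal incompressible fluid in three dimensions is described by the Euler equations
\begin{equation}\label{eq:Euler}
\rd_t\omg+u\cdot\nabla\omg=\omg\cdot\nabla u,\qquad \nabla\times u=\omg,\qquad \nabla\cdot u=0 .
\end{equation}
A basic problem is to decide, from the shape of the initial data alone, whether the term $\omg\cdot\nabla u$ must amplify the vorticity without bound. Choi and Jeong \cite{CJ} showed that this happens for a class of head-on collisions of vortex rings. Their argument, and its later improvements, use three structures: there is no swirl, the flow is symmetric under $z\mapsto-z$, and the vorticity has one sign in each half-space.

In this paper we keep axisymmetry and give up all three structures. Swirl then creates azimuthal vorticity of both signs, and the moments used in \cite{CJ} are no longer monotone. We replace them with a quantity built from the angle through which each particle has turned around the axis.

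\subsection{Main results}

Let $u=u^re_r+u^\theta e_\theta+u^ze_z$ be axisymmetric. We use the meridional coordinates $(q,z)$ with $q=r^2/2$, and we set
\[
\Gmm=ru^\theta,\qquad \xi=\frac{\omg^\theta}{r},\qquad \{f,g\}=f_qg_z-f_zg_q .
\]
The symbol $|A|$ denotes the area of a set $A$ in these coordinates. Two conditions on the data will be used.
\begin{itemize}
\item The swirl $\Gmm_0$ is \emph{pit-free} if, for every regular value $c\neq0$, each connected component of $\{\Gmm_0/c>1\}$ is a topological disc.
\item The datum is \emph{balanced} if $\xi_0=\{\Gmm_0,\Theta_0\}$ for some smooth bounded axisymmetric function $\Theta_0$. The meridional circulation around each regular level curve of $\Gmm_0$ is then zero. Pure swirl data $u_0=u_0^\theta e_\theta$ are balanced, with $\Theta_0=0$.
\end{itemize}
We also write $P(c)$ for the density of the distribution of $\Gmm_0$, that is, $P(c)=\int_{\{\Gmm_0=c\}}|\nabla_{q,z}\Gmm_0|^{-1}\ud\ell$.

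Our first two results concern $\bbR^3$. There we assume that, for some $\alpha\in(0,1)$,
\begin{equation}\label{eq:data}
u_0\in C^{2,\alpha}\cap L^2(\bbR^3)\ \text{is balanced, and}\ \Gmm_0\not\equiv0\ \text{is pit-free with bounded support.}
\end{equation}
Such a datum generates a unique classical solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\nrm{\omg(t)}_{L^\infty}$ is unbounded by the Beale--Kato--Majda criterion (see \cite{BKM,MB}).

\begin{theorem}[Infinite vortex stretching]\label{thm:max}
In addition to \eqref{eq:data}, assume that $\Gmm_0\ge0$ and that, for all small $c>0$, the set $\{\Gmm_0>c\}$ is connected and
\begin{equation}\label{eq:beta}
|\{0<\Gmm_0\le c\}|\le Cc^\beta\qquad\text{with some fixed }\beta>\tfrac14 .
\end{equation}
Then $\sup_{t<T^*}\nrm{\omg(t)}_{L^\infty}=\infty$. If $T^*=\infty$ and $P(c)\le C/c$ for a.e.\ $c>0$, then there are $\kappa=\kappa(\beta)>0$ and $c>0$ such that
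\[
\sup_{s\le t}\nrm{\omg(s)}_{L^\infty}\ge c\,t^{\kappa}\qquad\text{for all }t\ge0 .
\]
\end{theorem}

Condition \eqref{eq:beta} allows $\Gmm_0$ to vanish at the edge of its support to any order below four, so it admits velocities in $C^{3,\alpha}$. The next result needs no condition on the order of vanishing, on the sign of $\Gmm_0$, or on connectedness. In particular, it applies to $C_c^\infty$ data.

\begin{theorem}[Growth for all pit-free balanced data]\label{thm:smooth}
For every datum satisfying \eqref{eq:data},
\[
\sup_{t<T^*}\nrm{(1+r)^{1/4}\omg(t)}_{L^\infty}=\infty\qquad\text{and}\qquad\sup_{t<T^*}\nrm{\omg(t)}_{C^{1/2}}=\infty .
\]
\end{theorem}

\begin{remark}\label{rem:examples}
We give some examples.
\begin{itemize}
\item \textbf{Pure swirl}. Suppose that each nonempty set $\{z:\Gmm_0(q,z)/c>1\}$ is an interval. Then $\Gmm_0$ is pit-free, and so is any finite sum of such functions with disjoint supports. Theorem \ref{thm:max} applies, with a rate, to $\Gmm_0=(1-(q-2)^2-z^2)_+^k$ for $2<k<4$. It applies equally to the composition of this function with any compactly supported diffeomorphism of the open half-plane.
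\item \textbf{Collisions without symmetry}. Let $\Gmm_0$ be a smooth, radially decreasing bump about a point of the $(q,z)$ half-plane. Let $\xi_0$ be smooth and supported in an annulus where $\nabla\Gmm_0\neq0$, with zero mean on each circle. Integrating in the angle shows that the datum is balanced. Hence every smooth anti-parallel vorticity with compact support away from the axis is covered after an arbitrarily weak swirl is added. The reflection symmetry can then be broken in any way that keeps the circular means equal to zero.
\end{itemize}
\end{remark}

When the radius is bounded, the vorticity maximum grows for smooth data, and the balance condition can be replaced with an inequality. Let $\mathcal D=\{r<1\}\times(\bbR/L\mathbb Z)$ be a periodic pipe with an impermeable wall.

\begin{theorem}[Stable growth in a pipe]\label{thm:pipe}
Let $u_0$ be a smooth axisymmetric datum in $\mathcal D$. Assume that $\Gmm_0$ is pit-free, vanishes on $\{r=1\}$, and satisfies
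\begin{equation}\label{eq:open}
\nrm{\omg_0^\theta/r}_{L^2(\mathcal D)}<\nrm{ru_0^\theta}_{L^2(\mathcal D)} .
\end{equation}
Then either the solution loses smoothness in finite time, or $\sup_{t\ge0}\nrm{\omg(t)}_{L^\infty}=\infty$. If the solution is global and $P(c)\le C/|c|$ for a.e.\ $c$, then
\[
\sup_{s\le t}\nrm{\omg(s)}_{L^\infty}\ge c\,\Big(\frac{t}{\log t}\Big)^{1/3}\qquad\text{for all }t\ge2 .
\]
\end{theorem}

\begin{corollary}\label{cor:open}
The alternative in Theorem \ref{thm:pipe} holds on a nonempty $C^\infty$-open set of axisymmetric data with $u_0^\theta=0$ on the wall. It holds, with the stated rate, for the datum of Hou \cite{Hou}, where $L=1$ and
\begin{equation}\label{eq:Hou}
u_0=12000\,r(1-r^2)^{18}\,\frac{\sin 2\pi z}{1+12.5\sin^2\pi z}\,e_\theta .
\end{equation}
The rate persists after adding to \eqref{eq:Hou} any smooth meridional flow that satisfies \eqref{eq:open}.
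\end{corollary}

\subsection{Discussion}

\noindent\textbf{Anti-parallel flows without swirl}. The growth rates of \cite{CJ} were improved by Gustafson--Miller--Tsai \cite{GMT}, by Egamberganov--Yao \cite{EY}, who also treated smooth data, and by Cao--Fan--Qin \cite{CFQ}. Lim--Jeong \cite{LJ} proved the upper bound $t^{4/3}$ predicted by Childress. Del Pino--Juneman--Musso--Wei \cite{DJMW} constructed colliding patches that attain it. All of these lower bounds use the reflection symmetry. To our knowledge, Theorems \ref{thm:max} and \ref{thm:smooth} are the first results in $\bbR^3$ that give infinite vortex stretching for every datum in an explicit class without a symmetry plane.

\medskip

\noindent\textbf{Flows with swirl}. Swirling flows have long been studied numerically as candidates for blow-up \cite{GS,PS,Hou}. Finite-time blow-up from smooth axisymmetric data is now known. Chen--Hou \cite{CH} obtained it at a wall, Bang--Cheskidov--Hou \cite{BCH} in the interior between two cylinders, and \cite{Swirl} in $\bbR^3$. Those theorems give a stronger conclusion than ours, for data that are specially constructed. They do not decide what happens to a given bump of swirl.

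The closest result in spirit is that of Kiselev--Park--Yao \cite{KPY}. They combine monotone quantities with the geometry of level sets, and obtain growth for symmetric swirling flows in an annular cylinder. In Theorem \ref{thm:pipe} no symmetry in $z$ is assumed and the swirl may be supported away from the wall. The proof uses the wall to bound $r$, and discards its contribution to the monotonicity formula.

\medskip

\noindent\textbf{Origin of the monotone quantity}. The quantity $U$ below comes from pairing the impulse density with the horizontal dilation $r\rd_r$. It is an anisotropic relative of the Lagrangian conservation law attached to the scaling symmetry, which Shankar \cite{Sh} used to exclude time-periodic motions. Steady virial identities of a similar kind give the Liouville theorem of Chae--Constantin \cite{CC}. Expressing the derivative of a vorticity moment through squares of the velocity follows Egamberganov--Yao \cite{EY}. Viewing growth as a consequence of the differential winding of particles follows Drivas--Elgindi--Jeong \cite{DEJ}. The new point is that, for pit-free swirl, the winding around the axis enters this identity with the wrong sign.

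\medskip

\noindent\textbf{What is not proved}. We cannot tell whether the growth occurs in finite or infinite time, and we do not claim that the rates are optimal. For $C_c^\infty$ data in $\bbR^3$ we obtain growth of a weighted norm and of a H\"older norm, but not of $\nrm{\omg}_{L^\infty}$ itself. Some hypothesis like balance is necessary, because travelling vortex rings with swirl exist \cite{Tu}. In the pipe, the steady flows $\Gmm=\Gmm(r)$ show that the topological hypothesis cannot simply be dropped. We do not know whether it is needed in $\bbR^3$. Nothing here addresses perturbations that break axisymmetry.

\subsection{Outline of the proof}

Let $\Theta$ be $\Theta_0$ plus the angle through which a particle has turned around the axis. For a smooth balanced flow in $\bbR^3$, the argument has the following parts.
\begin{itemize}
\item \textbf{Monotonicity}. We have
\[
U(t):=\iint\Theta\,q\,\Gmm_q\ud q\ud z,\qquad \dot U=\iint\Big((u^r)^2+\tfrac12(u^z)^2\Big)\ud q\ud z\ge0 .
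\]
\item \textbf{Winding has the opposite sign}. Along a level curve of $\Gmm$, the derivative of $\Theta$ is exactly $\xi$. So if the vorticity stays bounded, $\Theta$ is nearly constant on each level curve. A curve that bounds a disc of area $A$ then contributes about $-|\Theta|A$ to $U$. Since $|\Theta|$ grows linearly in time, we get $U\to-\infty$, a contradiction.
\item \textbf{Truncation}. In $\bbR^3$, very weak swirl may be carried far from the axis, where the weight $q$ is large. We remove the weak and the critical levels from $U$. The removed vorticity occupies a small volume, so it induces a small velocity. The cost of this step is the weight in Theorem \ref{thm:smooth} and the exponent $1/4$ in \eqref{eq:beta}.
\end{itemize}

\subsection{Notation and conventions}

The meridional domain is $\Pi=(0,\infty)\times\bbR$ for $\bbR^3$, and $\Pi=(0,\frac12)\times(\bbR/L\mathbb Z)$ for the pipe. We write $\ud V=\ud q\ud z=r\ud r\ud z$. Integrals and $L^p$ norms of scalar functions are taken over $\Pi$ with respect to $\ud V$, unless stated otherwise. Constants $C,c,c_j>0$ may depend on the initial datum, and the letter $c$ also denotes a level of $\Gmm$. Any further dependence is displayed.

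When we work on a time interval $[0,t]$, the numbers $a\in\{0,\frac14\}$ and $M\ge1$ are such that
\begin{equation}\label{eq:M}
|\omg(s,x)|\le M(1+r)^{-a}\qquad\text{for all }x\text{ and all }s\le t .
\end{equation}

\section{Preliminaries}

\subsection{Axisymmetric flows with swirl}

Let $\psi$ be the Stokes stream function, normalized to vanish on the axis. Then
\[
u^r=-\frac{\psi_z}{r},\quad u^z=\psi_q,\quad \xi=-\psi_{qq}-\frac{\psi_{zz}}{2q},\quad \omg^r=-\frac{\Gmm_z}{r},\quad\omg^z=\Gmm_q .
\]
With $D=\rd_t+\{\psi,\cdot\}$, the Euler equations read (see \cite{MB})
\[
D\Gmm=0,\qquad D\xi=\frac{\rd_z(\Gmm^2)}{r^4}=\Big\{\Gmm,\frac{\Gmm}{2q}\Big\}.
\]
The meridional flow map preserves $\ud V$. Define $\Theta$ by
\begin{equation}\label{eq:Theta}
D\Theta=\frac{\Gmm}{2q},\qquad\Theta|_{t=0}=\Theta_0 .
\end{equation}
In the pipe we always take $\Theta_0=0$. By the Jacobi identity, $D\{\Gmm,\Theta\}=\{\Gmm,D\Theta\}=D\xi$. Therefore
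\begin{equation}\label{eq:Cauchy}
\xi=\{\Gmm,\Theta\}+\eta,\qquad D\eta=0 .
\end{equation}
Under \eqref{eq:data} we have $\eta\equiv0$. Thus $\omg$ vanishes outside the set $S(t)=\{\nabla\Gmm(t)\neq0\}$, whose area is finite and independent of time. In the pipe, $\eta|_{t=0}=\xi_0$.

Since $\Gmm$ vanishes on the axis and $\Gmm_q=\omg^z$, the bound \eqref{eq:M} gives
\begin{equation}\label{eq:axis}
|\Gmm|\le Mq .
\end{equation}

\subsection{Level curves of the swirl}

The functions $\Gmm(t)$ are $C^2$ and have the same critical values. By Sard's theorem these values form a compact null set, which contains $0$ in the case of $\bbR^3$. Let $c\ne0$ be a regular value and put $\sigma=\operatorname{sgn}c$. Since $\Gmm_0$ is pit-free, $\{\Gmm(t)=c\}$ is a finite union of Jordan curves $\gmm$. Each of them bounds a component of $\{\Gmm(t)/c>1\}$, whose area we call $A_\gmm$.

We parametrize $\gmm$ by $\frac{\mathrm d}{\mathrm d\tau}(q,z)=(-\Gmm_z,\Gmm_q)$, and let $T_\gmm$ be the period. The numbers $A_\gmm$ and $T_\gmm$ do not depend on time, and $P(c)=\sum_\gmm T_\gmm$. The coarea formula and the divergence theorem give
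\begin{equation}\label{eq:coarea}
\int_{\{\nabla\Gmm\neq0\}}g\ud V=\int_\bbR\sum_\gmm\oint_\gmm g\ud\tau\ud c,\qquad\oint_\gmm q\,\Gmm_q\ud\tau=-\sigma A_\gmm .
\end{equation}
Along $\gmm$ we have
\begin{equation}\label{eq:along}
\frac{\mathrm d\Theta}{\mathrm d\tau}=\xi-\eta,\qquad\frac{\mathrm dr}{\mathrm d\tau}=\omg^r .
\end{equation}

In $\bbR^3$, we call a smooth function $f$ a \emph{cutoff} if $f(0)=0$, $0\le f'\le1$, and $f'$ has compact support in the set of regular values. Put
\[
v(f)=|\{\nabla\Gmm_0\neq0,\ f'(\Gmm_0)\neq1\}|=\int_{\{f'\neq1\}}P(c)\ud c .
\]
Since $P\in L^1$, there are cutoffs with $v(f)$ arbitrarily small. On the support of $f'$, the number of curves and their periods are bounded above, while $A_\gmm$ and $|c|$ are bounded below by positive constants. These bounds depend on $f$.

\subsection{Biot--Savart estimates}

In this subsection the domain is $\bbR^3$.

\begin{lemma}\label{lem:BS}
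Let $E\subset\Pi$ satisfy $|E|\le v\le|S(0)|$, and let $\tilde E\subset\bbR^3$ be the corresponding solid of revolution. For $a\in\{0,\frac14\}$ and a point $x$ at distance $r$ from the axis,
\[
\int_{\tilde E}\frac{(1+r(y))^{-a}}{|x-y|^2}\ud y\le
\begin{cases}Cv^{1/3}&\text{for all }r,\\ Cv^{1/2}r^{-1/2-a}&\text{for }r\ge1.\end{cases}
\]
\end{lemma}

\begin{proof}
The first bound follows by rearrangement. Let $r\ge1$. The region $|x-y|\ge r/2$ contributes at most $Cvr^{-2}$, which is acceptable.

In the remaining region, $r(y)$ is comparable to $r$. Moreover $|x-y|^2\ge d^2+cr^2\vartheta^2$, where $d$ is the distance in the $(r,z)$ plane and $\vartheta\in[-\pi,\pi]$ is the azimuthal separation. Integration in $\vartheta$ leaves $Cr^{-a}\int d^{-1}$ over a set of $(r,z)$-area at most $Cv/r$. By rearrangement this is at most $Cr^{-a}(v/r)^{1/2}$.
\end{proof}

The next lemma says that bounded vorticity of finite volume cannot carry the energy far from the axis.

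\begin{lemma}\label{lem:energy}
Assume \eqref{eq:data} and \eqref{eq:M}. There are constants $c_0,C_0>0$ such that
\[
|S(s)\cap\{r<C_0M^8\}|\ge c_0M^{-2}\qquad\text{for all }s\le t .
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality and Lemma \ref{lem:BS}, $\int_{\tilde S}|x-y|^{-1}\ud y\le C(1+r)^{-1/4}$. Energy conservation then gives, for every $\rho\ge1$,
\[
0<\nrm{u_0}_{L^2(\bbR^3)}^2=\frac1{4\pi}\iint\frac{\omg(x)\cdot\omg(y)}{|x-y|}\ud x\ud y\le CM^2\big(\rho^{-1/4}+|S\cap\{r<\rho\}|\big).
\]
Take $\rho=C_0M^8$ with $C_0$ large.
\end{proof}

\section{Key inequalities}

\subsection{Monotonicity lemma}

For a stream function $\phi$, write $\chi[\phi]=q\phi_q-\phi$. Define
\[
U_f(t)=\int\Theta\,q\,\rd_q\big(f(\Gmm)\big)\ud V .
\]
In $\bbR^3$ the function $f$ is a cutoff, and then $f(\Gmm)$ is supported away from the axis by \eqref{eq:axis}. In the pipe we take $f(c)=c$. There $\Gmm$, $\Theta$ and $\psi$ are smooth functions of $(q,z)$ up to the boundary.

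\begin{lemma}\label{lem:Udot}
In both cases, $\dot U_f=-\int f'(\Gmm)\,(\xi-\eta)\,\chi[\psi]\ud V$.
\end{lemma}

\begin{proof}
Let $F=f(\Gmm)$ and $\chi=\chi[\psi]$. Differentiating $DF=0$ in $q$ gives $DF_q=-\{\psi_q,F\}$. Also $Dq=-\psi_z$. Since $\chi_q=q\psi_{qq}$ and $\chi_z=q\psi_{qz}-\psi_z$, we obtain
\[
D(qF_q)=-q\{\psi_q,F\}-\psi_zF_q=-\{\chi,F\}.
\]
Together with \eqref{eq:Theta}, this yields
\[
\dot U_f=\frac12\int\Gmm f'(\Gmm)\Gmm_q\ud V-\int\Theta\{\chi,F\}\ud V .
\]
The first integrand is the $q$-derivative of a function of $\Gmm$. Its integral is zero, because $\Gmm$ vanishes at both ends of each line $z=\text{const}$.

In the second term we integrate by parts. There is no boundary contribution, as $F_z=0$ on $\rd\Pi$. Hence $\int\Theta\{\chi,F\}\ud V=\int\chi\{F,\Theta\}\ud V$, and \eqref{eq:Cauchy} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:positive}
Let $\zeta=-\phi_{qq}-\phi_{zz}/(2q)$. In $\bbR^3$, assume that $\zeta\in C^1_c(\Pi)$ and that $\phi$ is its Stokes stream function. In the pipe, assume that $\phi$ is smooth and vanishes on $\rd\Pi$. Then
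\[
-\int\zeta\,\chi[\phi]\ud V\ge\int\Big(\frac{\phi_q^2}{2}+\frac{\phi_z^2}{2q}\Big)\ud V .
\]
\end{lemma}

\begin{proof}
We expand $-\zeta\chi[\phi]=(q\phi_q-\phi)(\phi_{qq}+\phi_{zz}/2q)$ and integrate each of the four terms by parts:
\begin{align*}
\int q\phi_q\phi_{qq}&=B-\frac12\int\phi_q^2, &-\int\phi\phi_{qq}&=\int\phi_q^2,\\
\frac12\int\phi_q\phi_{zz}&=-\frac14\int\rd_q(\phi_z^2)=0, &-\int\frac{\phi\phi_{zz}}{2q}&=\int\frac{\phi_z^2}{2q}.
\end{align*}
In the pipe, $B=\frac14\int_{\{r=1\}}\phi_q^2\ud z\ge0$. In $\bbR^3$, $B=0$. All other boundary terms vanish, because $\phi=O(q)$ at the axis, while $\phi=O(r^2|x|^{-3})$ and the velocity is $O(|x|^{-3})$ at infinity.
\end{proof}

\subsection{Estimate of the truncation error}

\begin{lemma}\label{lem:lower}
Assume \eqref{eq:data} and \eqref{eq:M}. Let $f$ be a cutoff and $v=v(f)$. Then $U_f(0)\ge-C$, with $C$ independent of $f$, and on $[0,t]$
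\[
\dot U_f\ge-CM^2\Big(v^{1/3}+v^{1/2}\int f'(\Gmm)\,(1+r)^{1/2-2a}\ud V\Big).
\]
\end{lemma}

\begin{proof}
The first claim follows from $|U_f(0)|\le\nrm{\Theta_0}_{L^\infty}\int q|\rd_q\Gmm_0|\ud V$.

Put $\zeta=f'(\Gmm)\xi$, and split $\psi=\phi+\tilde\phi$, where $\phi$ is the stream function of $\zeta$. By Lemmas \ref{lem:Udot} and \ref{lem:positive},
\[
\dot U_f\ge-\int|\zeta|\,|\chi[\tilde\phi]|\ud V .
\]
The vorticity of $\tilde\phi$ is $(1-f'(\Gmm))\omg^\theta e_\theta$. It vanishes outside a set of area $v$, so its velocity $\tilde u$ is bounded by $CM$ times the right-hand side of Lemma \ref{lem:BS}. Since
\[
\chi[\tilde\phi]=\frac{r^2}{2}\tilde u^z(r,z)-\int_0^r\rho\,\tilde u^z(\rho,z)\ud\rho,
\]
we find that $|\chi[\tilde\phi]|\le CMv^{1/3}r^2$ for $r\le1$, and $|\chi[\tilde\phi]|\le CM(v^{1/3}+v^{1/2}r^{3/2-a})$ for $r\ge1$. It remains to multiply by $|\zeta|\le f'(\Gmm)Mr^{-1}(1+r)^{-a}$ and to integrate.
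\end{proof}

\subsection{Estimate along level curves}

For a regular level curve $\gmm$, set
\[
m_\gmm=\min_\gmm\sigma\Theta,\qquad r_\gmm=\max_\gmm r .
\]

\begin{lemma}\label{lem:upper}
Under \eqref{eq:M}, in $\bbR^3$ and in the pipe,
\begin{equation}\label{eq:upper}
U_f\le-\int f'(c)\sum_\gmm m_\gmm A_\gmm\ud c+\frac M2\int f'(c)\sum_\gmm r_\gmm^2\oint_\gmm(\sigma\Theta-m_\gmm)\ud\tau\ud c .
\end{equation}
Moreover, on each curve,
\begin{equation}\label{eq:osc}
0\le\sigma\Theta-m_\gmm\le\oint_\gmm|\xi-\eta|\ud\tau .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:coarea}, $U_f=\int f'(c)\sum_\gmm\oint_\gmm\Theta\,q\,\Gmm_q\ud\tau\ud c$, and
\[
\oint_\gmm\Theta\,q\,\Gmm_q\ud\tau=-m_\gmm A_\gmm+\oint_\gmm(\sigma\Theta-m_\gmm)\,\sigma q\,\Gmm_q\ud\tau .
\]
Since $|q\Gmm_q|\le Mr_\gmm^2/2$ on $\gmm$, we obtain \eqref{eq:upper}. The bound \eqref{eq:osc} follows from \eqref{eq:along}.
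\end{proof}

This is the only step that uses the pit-free hypothesis. A curve bounding a hole would contribute $+m_\gmm A_\gmm$ to \eqref{eq:upper}.

\section{Infinite vortex stretching}

In this section we prove Theorem \ref{thm:max}. We may assume that $T^*=\infty$ and that $\frac14<\beta<\frac13$. Fix $t>0$, and let $M$ satisfy \eqref{eq:M} with $a=0$. Write $\bar\Gmm=\max\Gmm_0$, and define
\[
R(c)=\sup\{r:\ \Gmm(s,q,z)>c\ \text{for some }z\text{ and some }s\le t\}.
\]

\medskip

\noindent\textbf{Step 1}. \underline{Radial confinement of each level}. Put $c_*=c_1M^{-2/\beta}$. We take $c_1$ so small that $c_*\le\min\{1,\bar\Gmm/4\}$ and that, for all $0<c\le c_*$, the set $\{\Gmm_0>c\}$ is connected and $|\{0<\Gmm_0\le c\}|<c_0M^{-2}$.

Fix such a level $c$ and a time $s\le t$. By Lemma \ref{lem:energy}, the connected set $\{\Gmm(s)>c\}$ contains a point with $r<C_0M^8$. Its projection to the $r$-axis is an interval $I$. For each $r\in I$, the function $\Gmm$ goes from $0$ to $c$ along the vertical line, and $|\Gmm_z|\le Mr$. Hence
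\[
Cc^\beta\ge|\{0<\Gmm\le c\}|\ge\int_I\frac{c}{Mr}\,r\ud r=\frac{c}{M}\operatorname{length}(I).
\]
Since $2/\beta-1<7$, we conclude that
\begin{equation}\label{eq:R}
R(c)\le C(M^8+Mc^{\beta-1})\quad\text{for }c\le c_*,\qquad R(c_*)\le CM^8 .
\end{equation}

\medskip

\noindent\textbf{Step 2}. \underline{Lower bound for $U_f$}. Let $0<\eps\le c_*$. The critical values form a compact null set and $P\in L^1$. So we can choose a cutoff $f$ such that
\begin{itemize}
\item $f'$ is supported in $(\eps,\infty)$ and $v(f)\le C\eps^\beta$;
\item $f'=1$ on a subset of $[\bar\Gmm/2,3\bar\Gmm/4]$ of length at least $\bar\Gmm/8$.
\end{itemize}
We split $\{\Gmm>\eps\}$ into $\{\Gmm>c_*\}$ and the bands $\{2^j\eps<\Gmm\le2^{j+1}\eps\}$ with $2^j\eps\le c_*$. Using \eqref{eq:beta}, \eqref{eq:R} and $3\beta<1$, we get
\[
\int_{\{\Gmm>\eps\}}(1+r)^{1/2}\ud V\le CM^4+C\sum_j(2^j\eps)^\beta\big(M^4+M^{1/2}(2^j\eps)^{(\beta-1)/2}\big)\le CM^4\eps^{(3\beta-1)/2}.
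\]
Lemma \ref{lem:lower} therefore gives
\begin{equation}\label{eq:step2}
U_f(t)\ge-C-CM^6\eps^\mu\,t,\qquad\mu=\min\Big\{\frac\beta3,\ 2\beta-\frac12\Big\}>0 .
\end{equation}

\medskip

\noindent\textbf{Step 3}. \underline{Upper bound for $U_f$}. By \eqref{eq:Theta}, every curve satisfies $m_\gmm\ge-\nrm{\Theta_0}_{L^\infty}$. For $c\in[\bar\Gmm/2,3\bar\Gmm/4]$ we have the better bound
\[
m_\gmm\ge\frac{ct}{R(c_*)^2}-\nrm{\Theta_0}_{L^\infty},
\]
and also $\sum_\gmm A_\gmm\ge|\{\Gmm_0>3\bar\Gmm/4\}|>0$. Since $\int\sum_\gmm A_\gmm\ud c=\nrm{\Gmm_0}_{L^1}$, the first term in \eqref{eq:upper} is at most $C-c_2M^{-16}t$.

Let $\Lambda\ge1$ bound $T_\gmm$ for almost every level in the support of $f'$. On $\{\Gmm>\eps\}$ we have $r\ge(2\eps/M)^{1/2}$ by \eqref{eq:axis}, so $|\xi|\le M^{3/2}\eps^{-1/2}$ there. Also $R(\eps)\le CM^8/\eps$. By \eqref{eq:osc} and \eqref{eq:coarea}, the second term in \eqref{eq:upper} is at most
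\[
\frac M2R(\eps)^2\Lambda\int_{\{\Gmm>\eps\}}|\xi|\ud V\le CM^{19}\eps^{-5/2}\Lambda .
\]
Altogether,
\begin{equation}\label{eq:step3}
U_f(t)\le-c_2M^{-16}t+CM^{19}\eps^{-5/2}\Lambda .
\end{equation}

\medskip

\noindent\textbf{Step 4}. \underline{Conclusion}. Take $\eps=c_3M^{-22/\mu}$ with $c_3$ small. Then $\eps\le c_*$, and the coefficient of $t$ in \eqref{eq:step2} is at most $\frac12c_2M^{-16}$ in absolute value. Comparing \eqref{eq:step2} with \eqref{eq:step3} yields
\begin{equation}\label{eq:final}
t\le CM^{35}\eps^{-5/2}\Lambda .
\end{equation}
If the vorticity were bounded for all time, then $M$, $\eps$, $f$ and $\Lambda$ could be chosen independently of $t$. This contradicts \eqref{eq:final}.

If $P(c)\le C/c$, we may take $\Lambda=C/\eps$, and \eqref{eq:final} becomes $t\le CM^{35+77/\mu}$. We apply this with $M=1+\sup_{s\le t}\nrm{\omg(s)}_{L^\infty}$, which is comparable to the supremum itself because $\omg_0\not\equiv0$. This gives the rate, with $\kappa=(35+77/\mu)^{-1}$.\qed

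\section{Infinite growth for smooth data}

We now prove Theorem \ref{thm:smooth}. Suppose to the contrary that the weighted norm is bounded. Then $T^*=\infty$, and \eqref{eq:M} holds for all times with $a=\frac14$ and a fixed $M$. In this section constants may depend on $M$.

\medskip

\noindent\textbf{Step 1}. \underline{Oscillation on each curve}. Lemma \ref{lem:BS} gives $|u^r|\le C(1+r)^{-1/2}$. Hence $r\le C(1+t)^{2/3}$ on $S(t)$.

Let $f$ be a cutoff, and let $\gmm$ be a curve whose level lies in the support of $f'$. By \eqref{eq:along} and \eqref{eq:axis},
\[
r_\gmm\le\min_\gmm r+MT_\gmm,\qquad\min_\gmm r\ge C(f)^{-1}.
\]
Since $|\xi|\le M/r$, the bound \eqref{eq:osc} gives
\begin{equation}\label{eq:osc2}
0\le\sigma\Theta-m_\gmm\le\frac{C(f)}{1+r_\gmm}\qquad\text{on }\gmm .
\end{equation}
So the second term in \eqref{eq:upper} is at most $C(f)(1+t)^{2/3}$.

\medskip

\noindent\textbf{Step 2}. \underline{Linear growth of the winding}. Fix a cutoff $f_0$ with $v(f_0)\le\frac12c_0M^{-2}$. By Lemma \ref{lem:energy}, the set $\{f_0'(\Gmm)=1,\ r<C_0M^8\}$ has area at least $\frac12c_0M^{-2}$ at all times. Put
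\[
\tilde\Theta=(\operatorname{sgn}\Gmm)\,\Theta+\nrm{\Theta_0}_{L^\infty}\ge0 .
\]
By \eqref{eq:Theta},
\[
\frac{\mathrm d}{\mathrm dt}\int f_0'(\Gmm)\,\tilde\Theta\ud V=\int f_0'(\Gmm)\frac{|\Gmm|}{r^2}\ud V\ge c_4>0 .
\]
On the support of $f_0'$ we have $A_\gmm\ge c_5T_\gmm$. By \eqref{eq:osc2} we also have $T_\gmm\min_\gmm\tilde\Theta\ge\oint_\gmm\tilde\Theta\ud\tau-C(f_0)$ there. Therefore, for every cutoff $f$ with $f'\ge f_0'$,
\begin{align*}
\int f'(c)\sum_\gmm m_\gmm A_\gmm\ud c
&\ge\int f_0'(c)\sum_\gmm A_\gmm\min_\gmm\tilde\Theta\ud c-\nrm{\Theta_0}_{L^\infty}\nrm{\Gmm_0}_{L^1}\\
&\ge c_5\int f_0'(\Gmm)\,\tilde\Theta\ud V-C(f_0)\ \ge\ c_4c_5\,t-C(f_0).
\end{align*}
The constants $c_4$ and $c_5$ do not depend on $f$.

\medskip

\noindent\textbf{Step 3}. \underline{Contradiction}. For $a=\frac14$, Lemma \ref{lem:lower} reads $\dot U_f\ge-Cv(f)^{1/3}$, with $C$ independent of $f$. Combining this with Lemma \ref{lem:upper} and Steps 1 and 2, we obtain
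\[
-C-Cv(f)^{1/3}\,t\le U_f(t)\le-c_4c_5\,t+C(f_0)+C(f)(1+t)^{2/3}.
\]
Choose $f$ with $f'\ge f_0'$ and $Cv(f)^{1/3}\le\frac12c_4c_5$. The inequality then fails for large $t$. This proves the first assertion.

\medskip

\noindent\textbf{Step 4}. \underline{The H\"older norm}. Suppose that $\nrm{\omg(t)}_{C^{1/2}}\le N$, where the norm includes $\nrm{\omg}_{L^\infty}$. Let $h=|\omg(t,x)|$ at a point with $r\ge1$. Then $|\omg|\ge h/2$ on a disc of radius $(h/2N)^2\le\frac14$ in the $(r,z)$ plane. Hence $cr(h/N)^4\le|S(t)|=|S(0)|$, which means that $h\le CNr^{-1/4}$.

Thus $\nrm{(1+r)^{1/4}\omg(t)}_{L^\infty}\le C\nrm{\omg(t)}_{C^{1/2}}$, and the second assertion follows from the first.\qed

\section{Stable growth in a pipe}

\begin{proof}[Proof of Theorem \ref{thm:pipe}]
Assume that the solution is smooth for all times. The axial flux is conserved. After a Galilean change of variables along the axis, we may therefore assume that $\psi=0$ on $\rd\Pi$. Take $f(c)=c$, write $U=U_f$, and let $M=1+\sup_{s\le t}\nrm{\omg(s)}_{L^\infty}$.

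\medskip

\noindent\textit{Lower bound for $U$}. Since $q\le\frac12$, the Poincar\'e inequality in $q$ gives
\[
\nrm{\chi[\psi]}_{L^2}\le\Big(\frac12+\frac1{2\pi}\Big)\nrm{\psi_q}_{L^2}\le\nrm{\psi_q}_{L^2}.
\]
By Lemmas \ref{lem:Udot} and \ref{lem:positive},
\[
\dot U\ge\frac12\nrm{\psi_q}_{L^2}^2-\nrm{\psi_q}_{L^2}\nrm{\eta}_{L^2}\ge-\frac12\nrm{\xi_0}_{L^2}^2 .
\]
As $U(0)=0$, we get $U(t)\ge-\frac t2\nrm{\xi_0}_{L^2}^2$.

\medskip

\noindent\textit{Upper bound for $U$}. Since $r\le1$, equation \eqref{eq:Theta} gives $m_\gmm\ge|c|t$. So the first term in \eqref{eq:upper} is at most
\[
-t\int_0^\infty c\,|\{|\Gmm_0|>c\}|\ud c=-\frac t2\nrm{\Gmm_0}_{L^2}^2 .
\]
For $\Lambda\ge1$, let $E_\Lambda(t)$ be the union of the regular level curves with $T_\gmm>\Lambda$. This set moves with the fluid, and $|E_\Lambda|\to0$ as $\Lambda\to\infty$.

In the second term of \eqref{eq:upper}, we use \eqref{eq:osc} on the curves with $T_\gmm\le\Lambda$. On the other curves we use $\sigma\Theta-m_\gmm\le|\Theta|$. We also have $\nrm{\xi}_{L^1}=\iint|\omg^\theta|\ud r\ud z\le LM$ and $\nrm{\eta}_{L^1}=\nrm{\xi_0}_{L^1}$. Comparing the two bounds for $U$, we arrive at
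\begin{equation}\label{eq:pipe}
\delta\,t\le CM^2\Lambda+M\int_{E_\Lambda}|\Theta|\ud V,\qquad\delta:=\nrm{\Gmm_0}_{L^2}^2-\nrm{\xi_0}_{L^2}^2 .
\end{equation}
The hypothesis \eqref{eq:open} says exactly that $\delta>0$.

\medskip

\noindent\textit{Unbounded growth}. By \eqref{eq:axis}, $|\Theta|\le Mt/2$. If $M$ stayed bounded, we could fix $\Lambda$ so large that $M^2|E_\Lambda|\le\delta$ for all times. Then \eqref{eq:pipe} would give $\delta t/2\le CM^2\Lambda$ for every $t$, which is impossible.

\medskip

\noindent\textit{The rate}. If $P(c)\le C/|c|$, then $E_\Lambda\subset\{|\Gmm|\le\eps\}$ up to a null set, where $\eps=C/\Lambda$. Using \eqref{eq:Theta} and \eqref{eq:axis},
\[
\int_{E_\Lambda}|\Theta|\ud V\le\int_0^t\int_{\{|\Gmm|\le\eps\}}\frac{|\Gmm|}{2q}\ud V\ud s\le\frac{Lt}{2}\int_0^{1/2}\min\Big\{M,\frac\eps q\Big\}\ud q\le\frac{Ct\log(2+M\Lambda)}{\Lambda}.
\]
Choose $\Lambda=C_1M\log(2+M)$ with $C_1$ large. The last term in \eqref{eq:pipe} is then at most $\delta t/2$, and so $t\le CM^3\log(2+M)$. This proves the stated rate.
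\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
A smooth axisymmetric datum with $u_0^\theta=0$ on the wall has $\Gmm_0=q(1-2q)h$ with $h$ smooth on $\overline\Pi$. Consider the data that satisfy \eqref{eq:open} and the following condition. For each $q\in[0,\frac12]$, the function $h(q,\cdot)$ has exactly two critical points, a nondegenerate positive maximum and a nondegenerate negative minimum.

These conditions are open in the $C^\infty$ topology. They hold for the pure swirl datum with $h=\sin(2\pi z/L)$. They also imply that $\{\Gmm_0/c>1\}$ meets each circle $q=\text{const}$ in a proper arc or in the empty set. Hence each of its components is a disc, and Theorem \ref{thm:pipe} applies.

For the datum \eqref{eq:Hou} we have $\xi_0=0$ and $\Gmm_0=b(q)g(z)$, where
\[
b(q)=24000\,q(1-2q)^{18},\qquad g(z)=\frac{2\tan\pi z}{1+13.5\tan^2\pi z}.
\]
The function $g$ has one nondegenerate positive maximum and one nondegenerate negative minimum in each period. So $\Gmm_0$ is pit-free, by the same argument.

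It remains to bound $P$. On each half-period, $|c|P(c)$ is the density of the distribution of $\log b+\log|g|$, evaluated at $\log|c|$. Each of $\log b$ and $\log|g|$ has a single nondegenerate maximum, and its derivative is bounded away from zero outside any neighborhood of that point. The density of each is therefore the sum of a bounded integrable function and a function bounded by $Cx^{-1/2}\mathbf 1_{\{0<x<1\}}$, where $x$ is the distance below the maximum value. The convolution of two such densities is bounded. Hence $P(c)\le C/|c|$.

Adding a meridional flow does not change $\Gmm_0$, so the last assertion follows as well.
\end{proof}

\end{document}
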